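# Crepant resolutions of $\mathbb C^{2n}/\Gamma_n$ and of quiver varieties, without projectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bellamy and Craw proved that every projective crepant resolution of $\mathbb C^{2n}/(\Gamma\wr\mathfrak S_n)$ is a quiver variety. We remove the projectivity hypothesis, both there and for Dynkin quivers. For general Nakajima quiver varieties, where nonprojective resolutions exist, we prove that every proper crepant resolution is still a fine moduli space of modules over the preprojective algebra. We construct resolutions from nonlinear stability conditions, and show that for large framing there are no others.

## 1. Introduction

A *crepant resolution* of $Y$ is a proper birational crepant morphism from a smooth complex variety, taken up to isomorphism over $Y$. It is not assumed projective or locally projective.

Take a finite quiver with vertex set $I$, loops allowed, and vectors $v\in\mathbb Z_{>0}^I$, $w\in\mathbb N^I$. Add a vertex $\infty$ and $w_i$ arrows $\infty\to i$, and put $\alpha=(1,v)$. Let $\Pi^\lambda$ be the deformed preprojective algebra of the enlarged quiver. The affine quiver variety $Y$ parametrises semisimple $\Pi^0$-modules of dimension $\alpha$. We always assume one of the following.

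* **(S)** There is a simple $\Pi^0$-module of dimension $\alpha$.
* **(W)** The graph on $I$ is the McKay graph of a nontrivial finite $\Gamma\subset SL_2(\mathbb C)$, with $v=n\delta$, $n\ge2$ and $w=e_0$. Then $Y=\mathbb C^{2n}/\Gamma_n$, where $\Gamma_n=\Gamma\wr\mathfrak S_n$.

For generic $\theta$, the moduli space $X_\theta$ of $\theta$-stable modules is a projective crepant resolution of $Y$.

### Previous results

Every *projective* crepant resolution is some $X_\theta$. This is due to Bellamy–Craw [BC] in case (W) and to Bellamy–Craw–Schedler [BCS] in case (S). Locally projective crepant resolutions of these cones are projective [KS1].

Nonprojective crepant resolutions do exist. Arbo–Proudfoot [AP] constructed hypertoric examples, Hubbard [Hu] classified them for hyperpolygon spaces, and Kaplan–Schedler [KS2] gave further families. Fu [Fu, Problem 1] asked for all projective, and for all proper, symplectic resolutions of $\mathbb C^{2n}/\Gamma_n$. The first question is answered in [BC]. To my knowledge the second has remained open.

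### New results

**Theorem A.** *In case (W), and in case (S) when the graph on $I$ is Dynkin of type ADE, every crepant resolution of $Y$ is projective and isomorphic to some $X_\theta$.*

With the count in [BC], it follows that $\mathbb C^{2n}/\Gamma_n$ has exactly $\prod_i\frac{(n-1)h+d_i}{d_i}$ crepant resolutions. Here $h$ and $d_i$ are the Coxeter number and degrees of the Weyl group attached to $\Gamma$. In case (S), "Dynkin" cannot be weakened to "affine Dynkin": the four-pointed star of [KS2] has graph $\widetilde D_4$.

The general result needs some notation. Put $\mathfrak h=\{\lambda:\lambda\cdot\alpha=0\}\cong\mathbb C^I$. Let $\mathcal Y\to\mathfrak h$ parametrise semisimple $\Pi^\lambda$-modules of dimension $\alpha$, so that $Y=\mathcal Y_0$. A *brick* is a module with endomorphism ring $\mathbb C$. The bricks of dimension $\alpha$ have a fine moduli space $\mathcal B\to\mathfrak h$, a non-separated algebraic space, with a semisimplification map $\pi:\mathcal B\to\mathcal Y$.

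A vector or module is *unframed* if it vanishes at $\infty$. Each unframed $0<\gamma\le v$ defines a hyperplane $H_\gamma=\gamma^\perp\subset\mathfrak h$. Let $\mathfrak h^\circ$ be the complement of these hyperplanes, and let $H_\gamma^\circ$ be the part of $H_\gamma$ lying on no other one. Put
$$D=\{\beta:\ \beta\text{ and }\alpha-\beta\text{ are positive roots}\},$$
and let $\mathcal A$ be the set of indivisible unframed elements of $D$.

For $\gamma\in\mathcal A$, let $Z_\gamma^+\subset\mathcal B$ be the closure of the set of bricks over $H^\circ_\gamma$ having a nonzero unframed submodule. Define $Z_\gamma^-$ likewise with quotients. A *sign function* $\sigma:\mathcal A\to\{\pm\}$ gives
$$\mathcal X_\sigma=\mathcal B\smallsetminus\bigcup_{\gamma\in\mathcal A}Z_\gamma^{-\sigma(\gamma)},\qquad X_\sigma=\mathcal X_\sigma\cap\mathcal B_0 .$$
Call $\sigma$ *complete* if $\mathcal X_\sigma\to\mathcal Y$ is proper.

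**Theorem B.** *In cases (S) and (W), every crepant resolution of $Y$ is isomorphic to $X_\sigma$ for a complete sign function $\sigma$. In particular, it is a fine moduli space of $\Pi^0$-modules, and it extends to a simultaneous resolution of $\mathcal Y\to\mathfrak h$ that is an isomorphism over $\mathfrak h^\circ$.*

Thus all crepant resolutions of $Y$ are deformation equivalent, as predicted by the Fu–Namikawa conjecture [Fu, Conjecture 2].

A *polarisation* is a partition $D=P\sqcup N$ such that $\alpha$ is neither a sum of elements of $P$ nor a sum of elements of $N$. It is *linear* if $P=\{\beta\in D:\theta\cdot\beta>0\}$ for a generic $\theta$. A brick of dimension $\alpha$ is *$P$-stable* if it has no submodule with dimension vector in $N$. Let $X_P\subset\mathcal B_0$ be the open set of $P$-stable bricks.

**Theorem C.** *Assume (S). For every polarisation, $X_P$ is a smooth separated algebraic space, and $X_P\to Y$ is proper, birational and crepant.*

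For example, in the hyperpolygon case the polarisations with all leg roots in $P$ correspond to maximal intersecting families of sets of legs. Their numbers $81, 2646,\dots$ are those found in [Hu].

**Theorem D.** *Take any quiver, and suppose $w_i>2v_i$ for all $i$. Then (S) holds, and:*

1. *Polarisations correspond to partitions of the positive roots $\gamma\le v$ into two parts, such that no member of one part is a sum of members of the other.*
2. *The $X_P$ are pairwise non-isomorphic over $Y$, and every crepant resolution of $Y$ is one of them.*
3. *$X_P$ is a variety if and only if each of its points is $\theta$-stable for some $\theta$. It is projective over $Y$ if and only if $P$ is linear.*

I do not prove that every crepant resolution comes from a polarisation for arbitrary framing. Nor do I classify resolutions by algebraic spaces that are not schemes.

Several ideas come from elsewhere. Lemma 6 is the argument behind the smoothness of Nakajima's Hecke correspondences [Na]. The connectedness argument in Lemma 10 follows Białynicki-Birula–Sommese [BBS]. Section 6 adapts Langton's method [La]. Polarisations are analogous to the nonclassical stability conditions for compactified Jacobians [PT].

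## 2. Preliminaries

Write $(\ ,\ )$ for the symmetrised Euler form, $\cdot$ for the dot product, and $p(\beta)=1-\frac12(\beta,\beta)$. Vectors are ordered coordinatewise. A module killed by $\theta$ is $\theta$-stable if $\theta$ is positive on its proper nonzero submodules.

Let $\mu_\beta$ be the moment map in dimension $\beta$, and put $\mathcal E_\beta=\mu_\beta^{-1}\{\lambda:\lambda\cdot\beta=0\}$. At a brick, $\mu_\beta$ is a submersion onto the trace-zero subspace. So a brick deforms to every nearby $\lambda$ with $\lambda\cdot\beta=0$.

We use the following published results.

**(F1)** [CBK] For $\Pi^\lambda$-modules $M,M'$, the standard complex
$$\textstyle\bigoplus_i\operatorname{Hom}(M_i,M'_i)\to\bigoplus_a\operatorname{Hom}(M_{t(a)},M'_{h(a)})\to\bigoplus_i\operatorname{Hom}(M_i,M'_i)$$
has cohomology $\operatorname{Hom}(M,M')$, $\operatorname{Ext}^1(M,M')$, $\operatorname{Hom}(M',M)^*$. Hence
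$$\operatorname{ext}^1(M,M')=\hom(M,M')+\hom(M',M)-(\dim M,\dim M').$$

**(F2)** [CB1, CB2, CB3] Let $R_\lambda$ be the set of positive roots killed by $\lambda$.

* Modules of dimension $\beta$ exist if and only if $\beta\in\mathbb NR_\lambda$. The variety $Y_\lambda(\beta)$ of semisimple ones is then irreducible and normal.
* For such $\beta\ne0$, a simple module exists if and only if $(\gamma,\beta-\gamma)\le-2$ whenever $\gamma,\beta-\gamma\in\mathbb NR_\lambda\smallsetminus0$. Then $\beta$ is a root and $\mu_\beta^{-1}(\lambda)$ is reduced and irreducible.
* The map $\mu_\beta$ is flat if $p(\beta)\ge\sum p(\beta_j)$ for every decomposition of $\beta$ into positive vectors $\beta_j$.

**(F3)** [CB1, Theorem 1.3], [CB3, Theorem 6.3] Let $y\in Y_\lambda(\beta)$ have distinct simple summands of dimensions $\beta_t$. Its stratum has dimension $2\sum p(\beta_t)$. Its fibre in $\mu_\beta^{-1}(\lambda)$ has dimension at most $\beta\cdot\beta-1+p(\beta)-\sum p(\beta_t)$. The bound is stated there for $\lambda=0$. The Luna slice of [CB3, §4] reduces the general case to the zero fibre of a local quiver.

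**(F4)** [BS] A $\theta$-stable $\Pi^\lambda$-module of dimension $\beta$ exists if and only if $\beta$ is a positive root killed by $\lambda$ and $\theta$, and $p(\beta)>\sum p(\beta_j)$ for every proper decomposition into such roots.

**(F5)** [BC, Theorem 1.2, Proposition 5.7], [BCS, Theorems 1.1, 1.2] There is a cone $F$ of stability parameters with two properties.

* Every projective $\mathbb Q$-factorial terminal crepant model of $Y$ is $X_\theta$ for a generic $\theta\in F$.
* For generic $\theta,\theta'\in F$, the modules stable for both have complement of codimension at least two in $X_\theta$.

In case (W), $F$ is defined by $\theta\cdot\delta\ge0$ and $\theta\cdot a\ge0$ for all $a$ in the finite positive system $\Phi^+$.

In both of our cases,
$$(\alpha,\beta)\le0\quad\text{and}\quad(\beta,\alpha-\beta)<0\qquad\text{for }0<\beta<\alpha.\tag{1}$$
In case (S) this follows from (F2). In case (W), $(\alpha,e_i)\le0$ at every vertex, and $(\beta,\alpha-\beta)=-\beta_0-(\beta,\beta)<0$ for unframed $\beta$.

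Recall that real roots are indivisible, and that every nonzero integral vector proportional to an imaginary root is a root.

**Lemma 1.** *Let $\beta,\gamma$ be positive roots. If $(\beta,\gamma)<0$, then $\beta+\gamma$ is a root. If $(\beta,\gamma)>0$, $\beta\neq\gamma$ and $\beta$ is real, then $\beta-\gamma$ is a root.*

*Proof.* For the first claim, induct on the height of $\beta+\gamma$, whose support is connected. If it lies in the fundamental region, we are done. Otherwise $(\beta+\gamma,e_i)>0$ for a loop-free $i$. If neither root is $e_i$, apply $s_i$ and induct. If, say, $\beta=e_i$, then $(\gamma,e_i)=-1$ and $\beta+\gamma=s_i\gamma$.

For the second claim, move $\beta$ to some $e_i$ by the Weyl group. After applying $s_i$ if necessary, $\beta$ and $-\gamma$ have the same sign, and the first claim applies. ∎

**Lemma 2.** *Let $\beta$ lie in the fundamental region. Then $\mathcal E_\beta$ is irreducible and $\mu_\beta$ is flat, except possibly when $\beta=m\delta$, $m\ge2$, is supported on an affine Dynkin or Jordan quiver.*

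*Proof.* For $0<\gamma<\beta$, put $x_i=\gamma_i/\beta_i$ on the support of $\beta$. Kac's identity [Ka] reads
$$(\gamma,\beta-\gamma)=\sum_ix_i(1-x_i)\beta_i(\beta,e_i)+\tfrac12\sum_{i\ne j}(e_i,e_j)\beta_i\beta_j(x_i-x_j)^2 .$$
This is negative outside the excepted case. So in any proper decomposition of $\beta$ two parts pair negatively, and merging them does not decrease $\sum p$. Hence $\mu_\beta$ is flat.

For general $\lambda\perp\beta$, the vectors $\gamma<\beta$ killed by $\lambda$ are proportional to $\beta$. For these, $(\gamma,\beta-\gamma)$ is even and negative. By (F2) the general fibre of $\mathcal E_\beta$ is irreducible, and by flatness so is $\mathcal E_\beta$. ∎

**Lemma 3.** *The dimension vector $\beta$ of a brick is a root.*

*Proof.* The brick deforms to a general $\lambda\perp\beta$, so $\beta$ is a multiple of a root by (F2). Also $(\beta,\beta)\le2$ by (F1), which excludes proper multiples of real roots. ∎

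By Lemma 2, $\mathcal E_\alpha$, $\mathcal B$ and $\mathcal Y$ are irreducible. The space $\mathcal B$ is smooth over $\mathfrak h$, with symplectic fibres of dimension $2p(\alpha)$. Over $\mathfrak h^\circ$ all modules are simple and $\pi$ is an isomorphism. The variety $\mathcal Y$ is normal: in case (S) it is flat over $\mathfrak h$ with normal fibres, and for (W) see [BC, Lemma 4.14].

The diagonal of $\mathcal B$ is affine, since $\mathcal B$ is a free quotient of a variety by $GL(v)$. It is also an immersion. Indeed, where $\hom(M,M')\le1$ the projectivised Hom scheme is a closed subspace of $\mathcal B\times_{\mathfrak h}\mathcal B$, and isomorphisms form an open part of it. So $\mathcal B(\mathbb C)$ is a non-Hausdorff complex manifold.

We use two symmetries. *Scaling* the arrows contracts $\mathcal Y$ to its origin and preserves each $Z^\pm_\gamma$. *Duality* transposes all maps and interchanges each arrow with its reverse. It preserves $\lambda$, exchanges submodules with quotients, and exchanges $\mathcal X_\sigma$ with $\mathcal X_{-\sigma}$.

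## 3. Bricks and walls

**Lemma 4.** *Let $0<\gamma\le v$ be indivisible, and let $M$ be a non-simple module of dimension $\alpha$ over $H_\gamma^\circ$. Then $\gamma\in\mathcal A$, and each unframed composition factor of $M$ has dimension in $D\cap\mathbb N\gamma$.*

*Proof.* The unframed factors have dimensions that are roots in $\mathbb N\gamma$, so $\gamma$ is a root. The framed factor has dimension $\alpha-k\gamma$, also a root. By (1), $(\alpha-j\gamma,\gamma)<0$ for $1\le j\le k$. Lemma 1 and descending induction show that all these $\alpha-j\gamma$ are roots. ∎

**Proposition 5.** *$\mathcal X_\sigma$ is separated for every sign function $\sigma$.*

*Proof.* Let $\overline\Delta$ be the closure of the diagonal $\Delta$ in $\mathcal B\times_{\mathcal Y}\mathcal B$. The open immersion $\Delta\to\overline\Delta$ is affine. So each component $E$ of $\overline\Delta\smallsetminus\Delta$ has codimension one, that is, $\dim E=2p(\alpha)+\dim\mathfrak h-1$.

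By (F3), the fibres of $\mathcal B\times_{\mathcal Y}\mathcal B\to\mathfrak h$ have dimension at most $2p(\alpha)$. Since $E$ has no point over $\mathfrak h^\circ$, it dominates some $H_\gamma$. By Lemma 4 we may take $\gamma\in\mathcal A$.

Let $(M,M')\in E$ lie over $H^\circ_\gamma$. By semicontinuity there is a nonzero $f:M\to M'$, and it is not an isomorphism. If $f_\infty=0$, its image is an unframed quotient of $M$ and an unframed submodule of $M'$. Otherwise its kernel and cokernel are nonzero and unframed. Hence
$$E\subset(Z_\gamma^-\times Z_\gamma^+)\cup(Z_\gamma^+\times Z^-_\gamma),$$
so $E$ misses $\mathcal X_\sigma\times\mathcal X_\sigma$. ∎

Put $\sigma(j\gamma)=\sigma(\gamma)$ for $j>0$. We record three consequences of the definitions.

* A point of $Z^+_\gamma$ has a nonzero submodule with dimension in $\mathbb N\gamma$, since this condition is closed. So if it is $\theta$-stable, then $\theta\cdot\gamma>0$. The dual statement holds for $Z^-_\gamma$.
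* For generic $\theta$, the $\theta$-stable locus $\mathcal X_\theta$ therefore lies in $\mathcal X_{\operatorname{sign}\theta}$. It is dense and proper over $\mathcal Y$, so the two are equal by Proposition 5.
* If $\sigma$ is complete, then $\mathcal X_\sigma\to\mathcal Y$ is onto, and every nonempty closed scaling-invariant subset of $\mathcal X_\sigma$ meets $X_\sigma$. In particular $X_\sigma$ meets each $Z_\gamma^{\sigma(\gamma)}$, so the subset $X_\sigma\subset\mathcal B_0$ determines $\sigma$.

**Lemma 6.** *Let $M\in\mathcal B$, and let $B\subset M$ be an unframed brick with $\hom(M,M/B)=1$. Then $\dim B\in\mathbb N\gamma$ for some $\gamma\in\mathcal A$, and $M\in Z_\gamma^+$.*

*Proof.* Let $\mathfrak p$ be the space of graded endomorphisms preserving the subspace $B$. Restrict $\mu_\alpha$ to representations preserving $B$. It takes values in the codimension-two subspace $\mathfrak p'\subset\mathfrak p$ where the traces on $B$ and on $M/B$ vanish.

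A graded endomorphism $\phi$ is trace-orthogonal to the image of the differential at $M$ exactly when each $[\phi,M_a]$ kills $B$ and has image in $B$. In that case $M\xrightarrow{\phi}M\to M/B$ is a module map. After subtracting a scalar from $\phi$, we get $\phi(M)\subset B$. Then $\phi|_B$ is a module endomorphism, hence a scalar. So such $\phi$ span at most two dimensions modulo $\mathfrak p^\perp$, and the restricted map is a submersion onto $\mathfrak p'$.

Thus the pair $B\subset M$ deforms to every nearby $\lambda\in\mathfrak h$ killing $\dim B$. Now apply Lemma 4. ∎

**Lemma 7.** *Let $M\in\mathcal X_\sigma$ have an unframed submodule $A$ with $K=M/A$ simple. Suppose $\hom(A,S)\le-(\dim K,\dim S)$ for every simple quotient $S$ of $A$. Then $\sigma(\dim B)=+$ for every brick $B\subset A$.*

*Proof.* There are no maps in either direction between $K$ and an unframed module. By (F1), $\operatorname{Ext}^1(K,-)$ is exact on unframed modules. So $\operatorname{Ext}^1(K,A)$ surjects onto $\operatorname{Ext}^1(K,A/\operatorname{rad}A)$.

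By the hypothesis, a general class in $\operatorname{Ext}^1(K,A)$ therefore induces injections $\operatorname{Hom}(A,S)\to\operatorname{Ext}^1(K,S)$ for all simple $S$. The corresponding extension $M'$ has no nonzero unframed quotient, and lies in $\mathcal X_\sigma$ by openness. A map $M'\to M'/B$ is then determined by its component at $\infty$, so Lemma 6 applies. ∎

## 4. Proof of Theorem B

Let $\mathcal B^F$ be the union of the $\mathcal X_\theta$ over generic $\theta\in F$. We prove a slightly stronger statement.

**Theorem 8.** *Every crepant resolution $X\to Y$ is isomorphic to $X_\sigma$ for a complete $\sigma$ with $\mathcal X_\sigma\subset\mathcal B^F$.*

**Step 1: embedding $X$ in $\mathcal B^F_0$.** Let $U\subset X$ be affine open. By Hironaka, $U$ is open in a smooth variety that is projective and birational over $Y$. The canonical class of that variety is an effective exceptional divisor disjoint from $U$.

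Run the minimal model program over $Y$ [BCHM]. Every contracted curve lies in the support of this divisor or of its transform, so $U$ is untouched. The result is a projective $\mathbb Q$-factorial terminal crepant model. By (F5), $U$ embeds over $Y$ as an open subset of some $X_\theta$ with $\theta\in F$.

For two such sets $U,U'$, the resulting maps to $\mathcal B_0$ agree on $U\cap U'$ outside codimension two, again by (F5). The two families of modules are vector bundles, normalised to be trivial at $\infty$. By Hartogs' theorem they are isomorphic on all of $U\cap U'$. So the maps glue to a map $X\to\mathcal B_0^F$. It is locally an open embedding, it is injective on a dense open set, and $X$ is separated. Hence it is an open embedding.

**Step 2: deforming $X$.** We now use the classical topology. Choose a proper continuous function $|\cdot|:\mathcal Y\to\mathbb R_{\ge0}$ that is homogeneous of degree one for positive real scaling. Fix $T>0$, and let $X'\subset X$ be the compact set where $|\pi|\le T+1$.

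Choose Hermitian metrics on the tautological bundles of $X$, and let $b(x)$ be the module structure at $x$. The moment map is a submersion at $b(x)$. So for small $\lambda\in\mathfrak h$ there is a unique nearby $b(x,\lambda)$ with
$$\mu_\alpha(b(x,\lambda))=\lambda,\qquad b(x,\lambda)-b(x)\perp\ker d\mu_\alpha .$$
This defines a smooth map $\Psi$ over $\mathfrak h$ from a neighbourhood of $X'\times0$ in $X\times\mathfrak h$ to $\mathcal B^F$. It extends the embedding, so after shrinking it is a local diffeomorphism. Put
$$\mathcal Y'=\{y\in\mathcal Y:|y|<T,\ \|\lambda\|<\varepsilon\},\qquad\Omega=\{(x,\lambda):x\in X',\ \|\lambda\|<\varepsilon,\ |\pi\Psi|<T\}.$$
For small $\varepsilon$, the set $\Omega$ is open in $X\times\mathfrak h$, and $\pi\Psi:\Omega\to\mathcal Y'$ is proper.

Any path-connected scaling-invariant subset of $\mathcal Y$ meets $\mathcal Y'$ in a path-connected set, because paths can be scaled into $\mathcal Y'$. So over $\mathfrak h^\circ$, the map $\pi\Psi$ is a finite covering of a connected space.

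Choose $y\in Y\cap\mathcal Y'$ over which $X\to Y$ is an isomorphism. It has one preimage in $\Omega$, and $\pi\Psi$ is an immersion there. By properness, points near $y$ have at most one preimage. So the covering has degree one.

Thus $\Psi$ is a local homeomorphism from a Hausdorff space that is injective on a dense open set. It is therefore injective, and we identify $\Omega$ with an open subset of $\mathcal B^F$. Since $\mathcal Y$ is normal, $\Omega\to\mathcal Y'$ has connected fibres.

**Step 3: reading off signs.** Fix $\gamma\in\mathcal A$. Let $\Sigma\subset\mathcal Y$ be the set of non-simple points over $H^\circ_\gamma$. We claim that $\Sigma$ is connected.

For $\lambda\in H_\gamma^\circ$, let $k$ be maximal with $\alpha-k\gamma\in\mathbb NR_\lambda$. It does not depend on $\lambda$. Choose modules $S$ and $K$ of dimensions $\gamma$ and $\alpha-k\gamma$. Both are necessarily simple. The fibre $\Sigma_\lambda$ is the union of the images of the irreducible varieties $Y_\lambda(j\gamma)\times Y_\lambda(\alpha-j\gamma)$ for $1\le j\le k$. Each image contains $S^k\oplus K$, so $\Sigma_\lambda$ is connected. Deforming $S$ and $K$ gives local sections of $\Sigma\to H_\gamma^\circ$. This proves the claim.

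By Step 2, $\Omega\cap\pi^{-1}(\Sigma)$ is connected. Each of its points has a nonzero unframed submodule or a nonzero unframed quotient. It cannot have both, since it is $\theta$-stable for some $\theta$. Both conditions are closed, so only one occurs. As $\Omega$ is open, it misses one of $Z_\gamma^\pm$. Hence $\Omega\subset\mathcal X_\sigma$ for some $\sigma$.

**Step 4: conclusion.** By Proposition 5, $\mathcal X_\sigma\cap\pi^{-1}(\mathcal Y')$ is Hausdorff. The subset $\Omega$ is dense in it and proper over $\mathcal Y'$, so the two are equal. By scaling, $\sigma$ is complete and $\mathcal X_\sigma\subset\mathcal B^F$. Also $X$ and $X_\sigma$ agree where $|\pi|<T$. There are finitely many sign functions, so one of them works for arbitrarily large $T$. For that one, $X=X_\sigma$. ∎

## 5. Proof of Theorem A

Let $\sigma$ be as in Theorem 8. It suffices to show that $\sigma=\operatorname{sign}\theta$ for some $\theta$.

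**Lemma 9.** *Let $\gamma_1,\gamma_2$ be unframed positive real roots with $(\gamma_1,\gamma_2)=-1$ and $\gamma_3=\gamma_1+\gamma_2\in\mathcal A$. Then $\gamma_1,\gamma_2\in\mathcal A$ and $\sigma(\gamma_3)\in\{\sigma(\gamma_1),\sigma(\gamma_2)\}$.*

*Proof.* Put $\kappa=\alpha-\gamma_3$. By (1), $(\kappa,\gamma_j)\le-1$ for $j=1,2$. By Lemma 1 each $\kappa+\gamma_j$ is a root, so $\gamma_1,\gamma_2\in\mathcal A$.

Take $\lambda$ general in $H_{\gamma_1}\cap H_{\gamma_2}$. The unframed roots $\le v$ in $R_\lambda$ lie in a plane of type $A_2$, so they are $\gamma_1,\gamma_2,\gamma_3$. For $0\ne\beta\in\mathbb N\gamma_1+\mathbb N\gamma_2$ we have $(\beta,\kappa-\beta)\le-3$. By (F2) there are simple modules $S_1,S_2,K$ of dimensions $\gamma_1,\gamma_2,\kappa$.

The rest of the proof uses only completeness, so by duality we may assume $\sigma(\gamma_3)=+$. A nonsplit extension of $S_1$ by $S_2$ is a brick. Deform it and $K$ to simple modules over $H^\circ_{\gamma_3}$. Every point of $\mathcal X_\sigma$ above their direct sum has a submodule of dimension $\gamma_3$.

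By properness, some $M\in\mathcal X_\sigma$ above $S_1\oplus S_2\oplus K$ has a submodule $A$ of dimension $\gamma_3$. Then $M/A\cong K$ and $\hom(A,S_j)\le1$. Lemma 7, applied to a simple submodule of $A$, gives $\sigma(\gamma_j)=+$ for some $j\in\{1,2\}$. ∎

**The Dynkin case.** By Lemma 9, $\mathcal A$ is a lower ideal of the root poset. Moreover, both $\sigma^{-1}(+)$ and $\sigma^{-1}(-)$ are closed under those sums of two elements that lie in $\mathcal A$. Sommers and Tymoczko [ST, §6] prove that any such subset of a lower ideal is the intersection of the ideal with the inversion set of a Weyl group element. So $\sigma=\operatorname{sign}\theta$ for $\theta$ in a suitable Weyl chamber.

**Case (W).** By [BC, Lemma 4.3], $\mathcal A$ consists of $\delta$ and the roots
$$m\delta+a\quad(0\le m<n),\qquad m\delta-a\quad(0<m<n),\qquad a\in\Phi^+ .$$
Since $X_\sigma\subset\mathcal B^F$ meets each $Z_\gamma^{\sigma(\gamma)}$, we have $\sigma(\delta)=\sigma(m\delta+a)=+$.

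**Lemma 10.** *Let $\gamma=m\delta-a$ and $\gamma'=\gamma+\delta$, where $a\in\Phi^+$ and $1\le m\le n-2$. If $\sigma(\gamma)=+$, then $\sigma(\gamma')=+$.*

*Proof.* Take $\lambda$ general in $H_\delta\cap H_a$. For $\theta$ in the interior of $F$, stability of $\Pi^\lambda$-modules depends only on $s=(\theta\cdot a)/(\theta\cdot\delta)>0$. Write $\theta_s$ for such a parameter with $\theta_s\cdot\delta=1$. Stability in dimension $\alpha$ can change only at integer values of $s$.

We first construct $M_0\in Z_\gamma^-\cap Z_{\gamma'}^+$ that is stable for $m<s<m+1$.

By (F4) there are a $\theta_m$-stable module $B$ of dimension $\gamma$, and $\theta_{m+1}$-stable modules $A,K$ of dimensions $\gamma',\alpha-\gamma'$. For $K$, use that $p(\alpha-j\gamma')=n-j(j+m+1)$ decreases strictly in $j$.

The image of a map from $B$ to $A$ or $K$ has dimension $u\delta-u'a$ with $0\le u\le mu'$ and $u\ge(m+1)u'$. So it is zero. Since $(\gamma,\gamma')=2$, (F1) now gives a nonzero $f:A\to B$. It also gives
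$$\operatorname{ext}^1(K,A)=m+3,\qquad\operatorname{ext}^1(K,B)=m+2+\hom(K,B).$$
Hence there is a nonsplit extension $0\to A\to M_0\to K\to0$ with a nonzero map $M_0\to B$. If $\hom(K,B)>0$, any nonsplit extension will do. Otherwise take a nonzero class killed by $f_*$.

The module $M_0$ is stable for $s$ slightly below $m+1$, hence for all $m<s<m+1$. It is therefore $\theta_m$-semistable, so $M_0\to B$ is onto, with $\theta_m$-semistable kernel $K'$.

Since $\hom(M_0,K)=1$, Lemma 6 gives $M_0\in Z_{\gamma'}^+$. A map $K'\to M_0$ vanishing at $\infty$ has image with dimension in $\mathbb N\gamma$. By stability of $M_0$ for $s>m$, that image is zero. So $\hom(K',M_0)=1$, and the dual of Lemma 6 gives $M_0\in Z_\gamma^-$.

Now suppose $\sigma(\gamma)=+$ and $\sigma(\gamma')=-$. Then $M_0\notin\mathcal X_\sigma$. The projection $\overline\Delta\cap(\mathcal B\times\mathcal X_\sigma)\to\mathcal B$ is proper and birational. By Zariski's main theorem, its fibre $G\subset\mathcal X_\sigma$ over $M_0$ is connected.

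Each $M\in G$ lies in $\mathcal B^F$, so it is stable for a nonempty open interval of values $s>0$. This interval misses $(m,m+1)$, because each $\mathcal X_\theta$ is separated and $M\ne M_0$. So $G$ is the disjoint union of two open sets, according as the interval lies below $m$ or above $m+1$.

Since $M_0\in Z_\gamma^-$, it is a limit of non-simple bricks over $H^\circ_\gamma$. The fibres of the projection over these bricks lie in $Z_\gamma^+$. By properness $G$ meets $Z_\gamma^+$, and such a point is stable only for $s<m$. In the same way $G$ meets $Z^-_{\gamma'}$, and such a point is stable only for $s>m+1$. This contradicts connectedness. ∎

Put $k=n-1$. For $1\le m\le k$ define
$$\mathcal I_m=\{a\in\Phi^+:\sigma(m\delta-a)=-\},\qquad\mathcal J_m=\Phi^+\smallsetminus\mathcal I_m .$$
By Lemma 10, $\mathcal I_1\supseteq\dots\supseteq\mathcal I_k$. For $a+b=c$ in $\Phi^+$, apply Lemma 9 to
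$$(m\delta-c)+b=m\delta-a\qquad\text{and}\qquad(i\delta-a)+(j\delta-b)=(i+j)\delta-c .$$
The first relation shows that each $\mathcal I_m$ is a filter in the root poset. The second shows that for $i+j\le k$,
$$(\mathcal I_i+\mathcal I_j)\cap\Phi^+\subseteq\mathcal I_{i+j},\qquad(\mathcal J_i+\mathcal J_j)\cap\Phi^+\subseteq\mathcal J_{i+j}.$$
Since the filters are nested, also $(\mathcal I_i+\mathcal I_j)\cap\Phi^+\subseteq\mathcal I_k$ when $i+j>k$.

These conditions define a *geometric chain of filters*. By Athanasiadis [At, Theorem 3.6], every such chain has the form $\mathcal I_m=\{a:\langle a,x\rangle>m\}$, with $x$ in a dominant region of the $k$-extended Catalan arrangement. Define $\theta$ by $\theta\cdot\delta=1$ and $\theta\cdot a=\langle a,x\rangle$. Then $\sigma=\operatorname{sign}\theta$. ∎

## 6. Proof of Theorem C

Fix a polarisation. The definition gives
$$N=\alpha-P,\qquad D\cap\mathbb NP=P,\qquad D\cap\mathbb NN=N.\tag{2}$$

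**Lemma 11.** *Let $\rho$ be a positive root, and write $\alpha-\rho$ as a sum of positive roots. The summands can be grouped into partial sums $\xi_j\in D$ with $(\xi_i,\xi_j)\ge0$ for $i\ne j$, such that $\rho+\sum_{j\in J}\xi_j$ is a root for every index set $J$.*

*Proof.* Using Lemma 1, merge two summands whenever they pair negatively. When this stops, for $i\notin J$ we have
$$\Big(\xi_i,\ \rho+\sum_{j\in J}\xi_j\Big)\le(\xi_i,\alpha-\xi_i)<0 .$$
By Lemma 1 and induction, every $\rho+\sum_J\xi_j$ is a root. In particular each $\alpha-\xi_i$ is a root. ∎

**Lemma 12.** *If $\rho<\alpha$ is a positive root, then $\alpha-\rho\notin\mathbb NP\cap\mathbb NN$.*

*Proof.* Take a counterexample with $\xi=\alpha-\rho$ minimal. By Lemma 11 and (2), we can write $\xi=\sum\beta_j=\sum\nu_l$ with $\beta_j\in P$ and $\nu_l\in N$, both sums being as in Lemma 11.

Suppose some summand is real. It pairs positively with $\xi$, hence with a summand of the other sum. By Lemma 1, some $\epsilon=\beta_j-\nu_l$ with $(\beta_j,\nu_l)>0$ is then a root. By the symmetry between $P$ and $N$, assume $\epsilon>0$.

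By (1), $(\alpha-\beta_j,\nu_l)<0$. So $\alpha-\epsilon$ is a root and $\epsilon\in D$. Since $\beta_j=\nu_l+\epsilon$, (2) forces $\epsilon\in P$. Then $\xi-\nu_l$ is a nonzero element of $\mathbb NP\cap\mathbb NN$, and $\rho+\nu_l$ is a root. This contradicts minimality.

So all summands are imaginary, and they stay positive under the Weyl group. Choose a Weyl group element $g$ minimising the height of $g\xi$. The restriction $\eta$ of $g\xi$ to a connected component of its support lies in the fundamental region. Roots have connected support, so the root $g^{-1}\eta$ is a partial sum of each of the two sums. By Lemma 11 it lies in $D$. This contradicts (2). ∎

**Lemma 13.** *There are monoids $\overline P\supseteq P$ and $\overline N\supseteq N$ of dimension vectors, neither containing $\alpha$, whose union contains every positive root $\rho<\alpha$.*

*Proof.* Among monoids generated by positive roots $<\alpha$ and not containing $\alpha$, choose a maximal one $\overline P\supseteq P$ and a maximal one $\overline N\supseteq N$.

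Suppose $\rho\notin\overline N$. Then $\alpha\in k\rho+\overline N$ for some $k\ge1$, which we take minimal. Apply Lemma 11 to the resulting expression for $\alpha-\rho$. Each $\xi_j$ lies in $k'\rho+\overline N$ for some $k'<k$. If $\xi_j\in P$, then $\alpha=\xi_j+(\alpha-\xi_j)\in k'\rho+\overline N$, which is impossible. Hence $\alpha-\rho\in\mathbb NN$.

Likewise $\rho\notin\overline P$ implies $\alpha-\rho\in\mathbb NP$. By Lemma 12, these cannot both happen. ∎

*Proof of Theorem C.* Let $\mathcal X_P\subset\mathcal B$ be the open set of $P$-stable bricks. Define $\sigma(\gamma)=+$ exactly when $\gamma\in P$. By Lemma 4 and (2), a $P$-stable brick over $H^\circ_\gamma$ has no simple unframed submodule if $\gamma\in N$, and no simple unframed quotient if $\gamma\in P$. So $\mathcal X_P\subset\mathcal X_\sigma$, and $\mathcal X_P$ is separated.

For properness, put $\mathcal O=\mathbb C[[t]]$. Since $\mathcal X_P$ is separated and irreducible, it suffices to lift every arc $\operatorname{Spec}\mathcal O\to\mathcal Y$ whose generic point lies over $\mathfrak h^\circ$.

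The generic point gives an absolutely simple module $V$ over $\mathbb C((t))$ on which all paths have integral traces. By Burnside's theorem and nondegeneracy of the trace form, the paths generate an $\mathcal O$-order in $\operatorname{End}V$. So there is an invariant lattice $L_0$, and the order contains $t^c\operatorname{End}L_0$ for some $c$. We need an invariant lattice $L$ with $L/tL$ $P$-stable.

Call a finite-length module *negative* if all its quotients have dimension vector in $\overline N$. Extensions of negative modules are negative. Consider invariant lattices $L\supseteq L_0$ with $L/L_0$ negative. If $L\not\subset t^{-c}L_0$, then $L_0\subset tL$, so $L/L_0$ has a quotient of dimension $\alpha\notin\overline N$. These lattices are therefore bounded. Choose a maximal one $L$, and put $M=t^{-1}L/L\cong L/tL$.

We claim that every proper submodule of $M$ has dimension in $\overline P$. Otherwise take a minimal proper submodule $A$ with $\dim A\notin\overline P$. By minimality, no nonzero quotient $C$ of $A$ has dimension in $\overline P$.

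We show by induction on $C$ that $\dim C\in\overline N$. If $C$ is a brick, this follows from Lemmas 3 and 13. If not, $C$ has a nonzero non-invertible endomorphism. Its image and cokernel are smaller quotients of $A$ whose dimensions add up to $\dim C$.

So $A$ is negative, and its preimage in $t^{-1}L$ contradicts the maximality of $L$. This proves the claim.

Since $\alpha\notin\overline P$, we have $\overline P\cap N=\emptyset$. So $M$ has no submodule with dimension in $N$. Also $M$ is a brick, since a nonzero non-invertible endomorphism $f$ would give $\alpha=\dim\ker f+\dim\operatorname{im}f\in\overline P$. Thus $\mathcal X_P\to\mathcal Y$ is proper. By Proposition 5,
$$\mathcal X_P=\mathcal X_\sigma.\tag{3}$$

Finally, under (S) the space $\mathcal B_0$ is irreducible and symplectic, and $X_P$ contains the dense set of simple modules. So $X_P\to Y$ is birational and crepant. ∎

## 7. Proof of Theorem D

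The following lemma holds for any quiver.

**Lemma 14.** *Let $A,C$ be $\Pi^0$-modules of the same dimension $\beta\ne0$, with no nonzero maps between them in either direction. Let $U\ni A$ and $U'\ni C$ be $GL(\beta)$-invariant Zariski open subsets of $\mathcal E_\beta$. Then there are $A'\in U$ and $C'\in U'$, over the same $\lambda$, with $\operatorname{Hom}(C',A')\neq0$.*

*Proof.* Induct on the height of $\beta$.

Suppose $(\beta,e_i)>0$. By (F1), each of $A,C$ has the simple module $S_i$ as a submodule or as a quotient. It cannot be a submodule of one and a quotient of the other. So either it is a submodule of neither, or it is a quotient of neither.

The reflection functor at $i$ replaces $M_i$ by the cokernel of $M_i\to\bigoplus_{i\to j}M_j$. It is an equivalence, defined in families, from the $\Pi^\lambda$-modules for which this map is injective to the $\Pi^{s_i\lambda}$-modules for which $\bigoplus_{j\to i}M_j\to M_i$ is surjective. Applying it or its inverse reduces the lemma to the smaller vector $s_i\beta$.

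So assume $(\beta,e_i)\le0$ for all $i$. Modules split over the connected components of the support. Varying only one summand, we may assume $\beta$ lies in the fundamental region. If $\mathcal E_\beta$ is irreducible, take $A'=C'\in U\cap U'$.

By Lemma 2, the remaining case is $\beta=m\delta$. By the McKay correspondence, $\Pi^0$-modules are then finite-length sheaves on $\mathbb C^2$, equivariant for a finite subgroup of $SL_2$. Counting equations shows that each component of $\mu_\beta^{-1}(0)$ has dimension at least $\beta\cdot\beta+1$. By (F3), the sheaves supported at the origin form a set of dimension at most $\beta\cdot\beta$.

So $U$ and $U'$ each contain a sheaf with a summand supported on a free orbit. Translate both summands to the same general orbit. The resulting sheaves stay in $U$ and $U'$, and there is a nonzero map between them in each direction. ∎

*Proof of Theorem D.* For $0\le u\le v$ and unframed $\gamma>0$,
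$$-\big((1,u),\gamma\big)=w\cdot\gamma-(u,\gamma)>2(v-u)\cdot\gamma.\tag{4}$$
Hence every splitting of $(1,u)$ into two positive vectors has pairing at most $-3$. By (F2), for each $\lambda\perp(1,u)$ the simple modules are dense among modules of dimension $(1,u)$. So (S) holds and $D$ contains every positive root $\gamma\le v$. A decomposition of $\alpha$ has exactly one framed part, which gives statement 1.

Let $\sigma$ be complete, and let $R_\pm$ be the set of positive roots $\gamma\le v$ with $\sigma(\gamma)=\pm$. We show that $\sigma$ comes from a polarisation.

**(i)** *Every unframed brick submodule of a point $M\in\mathcal X_\sigma$ has dimension in $R_+$. Dually, unframed brick quotients have dimension in $R_-$.*

Let $A$ be the largest unframed submodule of $M$, and put $K=M/A$. Then $\operatorname{Hom}(A,K)=0$. By (F1), the cocycles defining extensions of $K'$ by $A$ form a vector bundle as $K'$ varies near $K$. So we can deform $M$ inside $\mathcal X_\sigma$, keeping $A$ fixed, until $K$ is simple. Since $\hom(A,S)\le\dim A\cdot\dim S$, inequality (4) lets us apply Lemma 7. This proves (i).

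Every nonzero module has a brick that is both a submodule and a quotient, namely the image of an endomorphism of least nonzero rank. So (i) gives:

**(ii)** *There is no nonzero map from an unframed quotient of a point of $\mathcal X_\sigma$ to a point of $\mathcal X_\sigma$ over the same $\lambda$.*

Splitting non-bricks by kernels and images of endomorphisms, (i) also gives:

**(iii)** *Unframed submodules of points of $\mathcal X_\sigma$ have dimension in $\mathbb NR_+$. Unframed quotients have dimension in $\mathbb NR_-$.*

**(iv)** *If $0<\beta\le v$ lies in $\mathbb NR_-$, then some point of $X_\sigma$ has a quotient of dimension $\beta$ with simple kernel. The dual statement holds for $\mathbb NR_+$.*

Write $\beta=\sum\gamma_j$ with each $\gamma_j\in R_-$ indivisible. Over $H^\circ_{\gamma_j}$, take a direct sum of two simple modules of dimensions $\gamma_j$ and $\alpha-\gamma_j$. A point of $\mathcal X_\sigma$ above it has a quotient of dimension $\gamma_j$. This condition is closed and scaling-invariant, so some point of $X_\sigma$ has such a quotient $C_j$.

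Let $K$ be a simple $\Pi^0$-module of dimension $\alpha-\beta$, and put $E=K\oplus\bigoplus C_j$. Since $\mathcal E_\alpha$ is irreducible, $E$ is the limit of an arc of simple modules. By completeness, this arc also has a limit $M\in X_\sigma$. By semicontinuity there is a nonzero map $E\to M$. It kills each $C_j$ by (ii), so it embeds $K$. This proves (iv).

Now suppose some $0<\beta\le v$ lies in $\mathbb NR_+\cap\mathbb NR_-$, and take it minimal. By (iv), there are modules $A$ and $C$ of dimension $\beta$ such that:

* $A$ is a submodule of a point of $X_\sigma$, with simple quotient;
* $C$ is a quotient of a point of $X_\sigma$, with simple kernel.

By (ii), $\operatorname{Hom}(C,A)=0$. A nonzero map $A\to C$ would thus not be an isomorphism. By (iii), its kernel and cokernel would contradict minimality. So $\operatorname{Hom}(A,C)=0$.

The simple quotient deforms to all nearby $\lambda\perp\beta$, and the extension cocycles again form a vector bundle. So the space of such extensions is smooth over $\mathcal E_\beta$. Hence every $A'$ in a Zariski neighbourhood of $A$ is a submodule of a point of $\mathcal X_\sigma$. Dually, every $C'$ near $C$ is a quotient of one. Lemma 14 now contradicts (ii).

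Therefore $P=R_+\cup(\alpha-R_-)$ defines a polarisation, and $X_\sigma=X_P$ by (3). By Theorem 8, every crepant resolution is some $X_P$.

It remains to prove uniqueness and statement 3. Take the composition factors of a non-simple module of dimension $\alpha$, and merge their dimension vectors as in Lemma 2 until two remain. These two pair to at most $-3$, so $\sum p(\beta_t)\le p(\alpha)-2$. By (F3), the non-simple bricks have codimension at least two in $\mathcal B_0$.

By Hartogs' theorem, as in Step 1, $X_P$ therefore has only one open embedding into $\mathcal B_0$ over $Y$. Its image determines $\sigma$, hence $P$. This finishes statement 2.

If $X_P$ is a variety, Theorem 8 now places it inside $\bigcup_\theta X_\theta$. Conversely, an open subspace of this union is a scheme. If $X_P$ is projective over $Y$, it equals some $X_\theta$ by (F5), so $P$ is linear. Conversely, a linear $P$ gives $X_P=X_\theta$. ∎

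## References

* [AP] M. Arbo, N. Proudfoot, *Hypertoric varieties and zonotopal tilings*, arXiv:1511.09138.
* [At] C. Athanasiadis, *On a refinement of the generalized Catalan numbers for Weyl groups*, Trans. AMS 357 (2005).
* [BBS] A. Białynicki-Birula, A. Sommese, *Quotients by $\mathbb C^*$ and $SL(2,\mathbb C)$ actions*, Trans. AMS 279 (1983).
* [BC] G. Bellamy, A. Craw, *Birational geometry of symplectic quotient singularities*, Invent. Math. 222 (2020); arXiv:1811.09979.
* [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. AMS 23 (2010).
* [BCS] G. Bellamy, A. Craw, T. Schedler, *Birational geometry of quiver varieties and other GIT quotients*, arXiv:2212.09623.
* [BS] G. Bellamy, T. Schedler, *Symplectic resolutions of quiver varieties*, Selecta Math. 27 (2021).
* [CB1] W. Crawley-Boevey, *Geometry of the moment map for representations of quivers*, Compositio Math. 126 (2001).
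* [CB2] W. Crawley-Boevey, *Decomposition of Marsden–Weinstein reductions for representations of quivers*, Compositio Math. 130 (2002).
* [CB3] W. Crawley-Boevey, *Normality of Marsden–Weinstein reductions for representations of quivers*, Math. Ann. 325 (2003).
* [CBK] W. Crawley-Boevey, Y. Kimura, *On deformed preprojective algebras*, J. Pure Appl. Algebra 226 (2022).
* [Fu] B. Fu, *Mukai flops and deformations of symplectic resolutions*, Math. Z. 253 (2006).
* [Hu] A. Hubbard, *All crepant resolutions of hyperpolygon spaces via their Cox rings*, arXiv:2406.04117.
* [Ka] V. Kac, *Infinite root systems, representations of graphs and invariant theory*, Invent. Math. 56 (1980).
* [KS1] D. Kaplan, T. Schedler, *Crepant resolutions of stratified varieties via gluing*, arXiv:2311.07539.
* [KS2] D. Kaplan, T. Schedler, *Nonprojective crepant resolutions of quiver varieties*, arXiv:2505.08624.
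* [La] S. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).
* [Na] H. Nakajima, *Quiver varieties and Kac–Moody algebras*, Duke Math. J. 91 (1998).
* [PT] N. Pagani, O. Tommasi, *Stability conditions for line bundles on nodal curves*, Forum Math. Sigma 12 (2024).
* [ST] E. Sommers, J. Tymoczko, *Exponents for $B$-stable ideals*, Trans. AMS 358 (2006).
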